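\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Several Limit Sets]{Fatou Components with Several Limit Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the limit sets of non-recurrent invariant Fatou components of holomorphic endomorphisms of $\PP^2$. Assuming that a component has only one limit set, Lyubich and Peters listed the possible types of this set, and Boc-Thaler, Forn{\ae}ss and Peters realized the last missing type, the punctured disk. Whether the assumption always holds was left open. We show that it can fail, even for a polynomial map of $\C^2$: we construct an invariant component whose limit sets include four fixed points and four disjoint curves. We then classify limit sets without the uniqueness assumption. Exactly one new type appears.
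\end{abstract}

\maketitle

\section{Introduction}

Consider a holomorphic map $F:\PP^2\to\PP^2$ of degree at least $2$. Its \emph{Fatou set} is the largest open set on which the iterates $F^n$ form a normal family, and the connected components of this set are the \emph{Fatou components}. The map $F$ sends each component onto a component, and $\Omega$ is \emph{invariant} if $F(\Omega)=\Omega$.

For a rational function of one variable every Fatou component is eventually periodic \cite{Su}, and an invariant component is an attracting basin, a parabolic basin, a Siegel disk or a Herman ring. In each of the four cases all limits of the iterates on the component have the same image. This paper is about the failure of that property in two variables. The notion of recurrence below comes from Bedford and Smillie \cite{BS}.

\begin{definition}
Let $\Omega$ be an invariant Fatou component. A \emph{limit map} is a locally uniform limit $h=\lim F^{n_j}$ on $\Omega$ with $n_j\to\infty$, and its image $h(\Omega)$ is a \emph{limit set}. The component is \emph{non-recurrent} if no orbit in $\Omega$ accumulates at a point of $\Omega$, that is, if all limit sets lie in $\partial\Omega$.
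\end{definition}

Recurrent components are understood through the work of Forn{\ae}ss and Sibony \cite{FS} and of Ueda \cite{Ue}. Such a component is an attracting basin, or a Siegel domain, or its orbits converge to a rotating disk or annulus inside it. For non-recurrent components the following was obtained in \cite{LP}.

\begin{theorem}[Lyubich-Peters]\label{thm:LP}
Suppose that the non-recurrent invariant Fatou component $\Omega$ has only one limit set. Then this set is a fixed point, or it is a disk, an annulus or a punctured disk on which $F$ is an irrational rotation.
\end{theorem}

The first three types were known to exist. The list was shown to be sharp in \cite{BFP}.

\begin{theorem}[Boc-Thaler, Forn{\ae}ss, Peters]\label{thm:BFP}
There is a polynomial map of $\C^2$, extending holomorphically to $\PP^2$, with a non-recurrent invariant Fatou component whose unique limit set is a punctured disk.
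\end{theorem}

These two theorems would describe all limit sets if the limit set were always unique. Whether it can depend on the limit map was asked in \cite[Question 30]{LP}, and this is singled out in \cite{BFP} as the principal obstacle in the non-recurrent case. Astorg and Boc Thaler \cite{ABT} constructed a component which would be an example if it were periodic, but they expect it to be wandering. For transcendental automorphisms of $\C^2$, escaping components with two limit sets in the line at infinity are known \cite{BBS}; see also \cite{JL,BSZ}. Those maps do not extend to $\PP^2$.

We answer the question within the class of maps of Theorem \ref{thm:BFP}. Let $\sigma(x,y)=(-y,x)$. For $i\in\mathbb{Z}/4\mathbb{Z}$ let $v_i=\sigma^i(1,-1)$ be the vertices of the real square $[-1,1]^2$, let $I_i$ be the open side from $v_{i-1}$ to $v_i$, and let $L_i=\sigma^i(\{y=-1\})\subset\C^2$ be the complex line containing $I_i$.

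\begin{theorem}\label{main}
For every sufficiently large odd $d$ there is a polynomial map $F$ of $\C^2$ with real coefficients, extending to a holomorphic endomorphism of $\PP^2$ of degree $d$, which has a bounded non-recurrent invariant Fatou component $\Omega$ with the following properties.
\begin{enumerate}
\item Each of the four points $v_i$ is a limit set of $\Omega$.
\item Each side $I_i$ lies in a limit set $\Sigma_i$, which is a domain in $L_i$. The four sets $\Sigma_i$ are pairwise disjoint, and on $\Sigma_i$ the iterates of $F$ converge to $v_i\notin\Sigma_i$.
\item For every $p\in\Omega$ the sequence of measures $\frac1n\sum_{m<n}\delta_{F^m(p)}$ diverges.
\end{enumerate}
\end{theorem}

The sets $\Sigma_i$ are of none of the types in Theorem \ref{thm:LP}. Our second result says that they represent the only missing type.

\begin{theorem}\label{thm:classification}
Let $\Sigma$ be any limit set of a non-recurrent invariant Fatou component of a holomorphic endomorphism $F$ of $\PP^2$ of degree at least $2$. Then one of the following holds.
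\begin{enumerate}
\item $\Sigma$ is a fixed point.
\item $\Sigma$ is an injectively immersed disk, annulus or punctured disk, on which $F$ is an irrational rotation.
\item\label{case:escape} $\Sigma$ is an injectively immersed hyperbolic Riemann surface, and every orbit in $\Sigma$ eventually leaves every compact subset of this surface.
\end{enumerate}
All of these possibilities occur. In Case \eqref{case:escape} the limit set is not unique.
\end{theorem}

Let us describe the mechanism behind Theorem \ref{main}. The sides of the square form a heteroclinic cycle between four fixed points at which $F$ is tangent to the identity. Orbits spiral towards this cycle, and each quarter turn takes about twice as long as the previous one. In suitable coordinates the quarter turns converge to a map $R$, and $F$ itself becomes a translation commuting with $R$. We need a connected stable region for $R$ that is invariant under this translation, since such a region joins a point to its image under $F$. We obtain it from an attracting curve on which $R$ acts, modulo the translation, as a Diophantine rotation. The Jacobian of $R$ has mean $2$, but its logarithm has negative mean, and the rotation turns this into contraction.

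Theorem \ref{thm:classification} starts from two known results. In the first, hyperbolicity is due to \cite{We} and smoothness to \cite{LP}. The second is classical, see \cite[Theorem 5.2]{Mi}.

\begin{theorem}[Weickert, Lyubich-Peters]\label{thm:smooth}
Let $h$ be a limit map of a non-recurrent invariant Fatou component $\Omega\subset\PP^2$. Then $h(\Omega)$ is a fixed point, or it is an injectively immersed hyperbolic Riemann surface onto which $h$ maps holomorphically.
\end{theorem}

\begin{theorem}\label{thm:surface}
A holomorphic self-map of a hyperbolic Riemann surface has an attracting fixed point, or has finite order, or is an irrational rotation of a disk, an annulus or a punctured disk, or else all its orbits eventually leave every compact set.
\end{theorem}

What is new in Theorem \ref{thm:classification} is therefore that the last alternative of Theorem \ref{thm:surface} occurs on a limit set, while the first does not. Section 2 contains the proof of Theorem \ref{main}. In Section 3 we rule out attracting fixed points and deduce Theorem \ref{thm:classification}.

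\begin{remark}
Our construction borrows several ideas. Producing Fatou components from a limit of long passages near a parabolic point goes back to \cite{ABDPR}. Geometrically growing passage times, and attracting curves for the limiting map, were used in \cite{ABT} to construct wandering domains with rank one limit maps; see also \cite{BT}. Divergent time averages near a heteroclinic cycle are familiar from Bowen's example for planar flows \cite{Ta}, and they occur on wandering Fatou components in \cite{BB}. The proof of Lemma \ref{lem:curve} is the Newton scheme of Levi and Moser \cite{LM}, with a drift parameter as in dissipative KAM theory \cite{CCL}.
\end{remark}

\section{Construction of a square of limit sets}

All maps in this section have the form
\begin{equation}\label{map}
F(x,y)=\bigl(A(x,y),A(y,-x)\bigr),\qquad A(x,y)=x+(1-x^2)^2H(x,y),
\end{equation}
where $H$ is a real polynomial which is \emph{odd}, meaning that $H(-x,-y)=-H(x,y)$. Such a map commutes with $\sigma$, preserves the lines $L_i$, and is tangent to the identity at the points $v_i$.

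We write $S_s=\{|\im t|<s\}$ and $\br{t}=1+|t|$. The function $\phi(x)=x/(1-x^2)$ maps the unit disk $\D$ conformally onto $\C\setminus\{iu: u\in\R,\ |u|\ge\frac12\}$. Let $\psi$ be its inverse. On $\D^2$ we use the coordinates $X=\phi(x)$, $Y=\phi(y)$, in which $\sigma$ is given by the same formula as before. As $\re X\to\pm\infty$ we have $\psi(X)=\pm1-\frac1{2X}+O(X^{-2})$. Hence
\begin{equation}\label{eq:distance}
1-|x|\asymp|1-x^2|\asymp\br{X}^{-1}
\end{equation}
for $X\in S_{1/4}$, and also when $\im X$ is bounded and $|\re X|$ is large.

We begin with a model for the dynamics along the side $I_0$. Put $\theta=(\sqrt5-1)/2$ and
\begin{equation*}
E_0(t)=\int_0^t\frac{14\,du}{25-24\cos2\pi u},\qquad b_0(t)=t+\theta+E_0(t-\theta).
\end{equation*}
For real $t$ the derivative $E_0'(t)=\frac78|1-\frac34e^{2\pi it}|^{-2}$ is twice a Poisson kernel. Therefore $E_0'\ge\frac27$ on $\R$, and
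\begin{equation}\label{eq:mean}
E_0(t+1)=E_0(t)+2,\quad b_0(t+1)=b_0(t)+3,\quad \int_0^1\log E_0'=\log\tfrac78<0.
\end{equation}
With $\chi(t)=(1+e^{-t/20})^{-1}$ we define
\begin{equation*}
\Phi_0(t)=t+\chi(t)(E_0(t)-t),\qquad \Theta_0(t)=-2t+\chi(t)b_0(t).
\end{equation*}
For real $t$ we have $E_0(t)-t\ge t-2$ and $\frac1{20}(t-2)\chi(t)\ge-\frac1e-\frac1{10}>-\frac12$. Consequently
\begin{equation*}
\Phi_0'=\chi E_0'+(1-\chi)\Bigl(1+\tfrac1{20}\chi\cdot(E_0-t)\Bigr)\ge\tfrac27\quad\text{on }\R.
\end{equation*}

Fix $\rho\in(0,1)$ so small that the functions above are holomorphic near $\overline{S_{4\rho}}$ with bounded derivatives, that $\re\Phi_0'\ge\frac14$ there, and that $\cD=\Phi_0(\overline{S_{4\rho}})$ lies in $S_{1/4}$. By \eqref{eq:mean} and the unique ergodicity of the rotation by $\theta$, we may also assume that for some $J\ge1$
\begin{equation}\label{eq:product}
\prod_{j=1}^J|E_0'(t-j\theta)|\le\tfrac12\qquad(t\in S_\rho).
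\end{equation}
Since the strip is convex, $\Phi_0:\overline{S_{4\rho}}\to\cD$ is bi-Lipschitz. We can thus define $\alpha_0,\beta_0$ on $\cD$ by
\begin{equation*}
\alpha_0(\Phi_0(t))=\Phi_0(t+1)-\Phi_0(t),\qquad \beta_0(\Phi_0(t))=\Theta_0(t+1)-\Theta_0(t).
\end{equation*}
The pair $(\alpha_0,\beta_0)$ tends exponentially fast to $(1,-2)$ as $\re X\to-\infty$, and to $(2,1)$ as $\re X\to+\infty$. Finally let
\begin{equation*}
\gamma(X)=(1-\psi(X)^2)^2,\qquad c_0(t)=\sum_{j\in\mathbb{Z}}\gamma(\Phi_0(t+j)).
\end{equation*}
The series converges by \eqref{eq:distance}, and $c_0$ is positive on $\R$. In what follows \emph{periodic} means $1$-periodic, and a holomorphic function is called \emph{real} if it is real on $\R$.

Our first lemma approximates the model by polynomial maps.

\begin{lemma}\label{lem:polynomial}
Let $\epsilon>0$. For every sufficiently large odd $d$ there are maps $F_\lambda$, $\lambda\in\R$, of the form \eqref{map} that extend to endomorphisms of $\PP^2$ of degree $d$, and real holomorphic functions $\alpha,\beta$ on $\cD$ with
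\begin{equation}\label{eq:close}
|\alpha(X)-\alpha_0(X)|+|\beta(X)-\beta_0(X)|\le\epsilon\br{X}^{-2},
\end{equation}
such that the following holds. Fix $\lambda$ and $M$. If $|\im Y|\le M$ and $-\re Y$ is sufficiently large, then for all $X\in\cD$ the image of $(X,Y)$ lies in $\D^2$, and uniformly
\begin{equation}\label{eq:side}
F_\lambda(X,Y)=\bigl(X+\alpha(X),\,Y+\beta(X)+\lambda\gamma(X)\bigr)+O\Bigl(\frac1{\br{X}|Y|}+\frac1{|Y|^2}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
The function $1/\phi$ is a local coordinate at $x=\pm1$. Hence the translation $X\mapsto X+\kappa$, written in the variable $x$, is holomorphic at $\pm1$. It has the form $x+(1-x^2)^2h_\kappa(x)$, where $h_\kappa(\pm1)=\kappa/2$ and $h_{-\kappa}(-x)=-h_\kappa(x)$. By interpolation we choose an odd real polynomial $H_*$ whose $1$-jets at $(-1,-1)$, $(1,-1)$, $(1,1)$, $(-1,1)$ are those of $h_1(x)$, $h_2(x)$, $h_{-1}(x)$, $h_{-2}(x)$ respectively, viewed as functions of $(x,y)$.

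The set $\cK=\psi(\cD)\cup\{\pm1\}$ is a closed Jordan domain, symmetric about $\R$. Consider the functions
\begin{align*}
P_0(x)&=\frac1{(1-x^2)^2}\left(\frac{\psi(X+\alpha_0(X))-x}{(1-x^2)^2}-H_*(x,-1)\right),\\
Q_0(x)&=\frac1{(1-x^2)^2}\left(\frac{\beta_0(X)}2-H_*(-1,-x)\right).
\end{align*}
They are holomorphic inside $\cK$. They extend continuously to $\pm1$, by the choice of the jets and the exponential convergence of $\alpha_0$ and $\beta_0$. Given $\epsilon'>0$, Mergelyan's theorem provides polynomials $P,Q$ within $\epsilon'$ of $P_0,Q_0$ on $\cK$, and by symmetry we can take them real. Set
\begin{align*}
H={}&H_*+(1-x^2)^2\,\frac{(1-y)P(x)-(1+y)P(-x)}2\\
&+(1-y^2)^2\,\frac{(1-x)Q(-y)-(1+x)Q(y)-\lambda x}2+\eta\,x(1-x^2)^N.
\end{align*}
Here $N$ is any integer so large that $2N+1$ exceeds the degrees of the other terms for all $\lambda$, and $\eta>0$ is so small that $|\eta x(1-x^2)^{N-2}|\le\epsilon'$ on $\cK$. The polynomial $H$ is odd. The resulting map $F_\lambda$ has degree $d=2N+5$ and leading part $(-1)^N\eta\,(x^d,y^d)$, so it extends holomorphically to $\PP^2$.

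Let $a(x,y)=\phi(A(x,y))-\phi(x)$. A computation gives
\begin{equation}\label{eq:a}
a=\frac{H\cdot(1+xA)}{1-2x(1-x^2)H-(1-x^2)^3H^2},
\end{equation}
and the denominator equals $(1-A^2)/(1-x^2)$. Define $\alpha$ and $\beta$ by
\begin{equation*}
\alpha(X)=a(x,-1),\qquad \beta(X)+\lambda\gamma(X)=a(-1,-x)=2H(-1,-x).
\end{equation*}
Neither depends on $\lambda$. We have $\beta-\beta_0=2(1-x^2)^2(Q-Q_0)$ and
\begin{equation*}
|A(x,-1)-\psi(X+\alpha_0(X))|\le2\epsilon'|1-x^2|^4.
\end{equation*}
Note that $X+\alpha_0(X)\in\cD$. So for small $\epsilon'$, \eqref{eq:distance} shows that $1-|A(x,-1)|\asymp\br{X}^{-1}$, and that $\phi'=O(\br{X}^2)$ on the segment joining $A(x,-1)$ to $\psi(X+\alpha_0(X))$. This gives \eqref{eq:close} if $\epsilon'$ is small enough.

For $y$ near $-1$ we have $A(x,y)-A(x,-1)=O(|1+y|\br{X}^{-2})$ and $A(y,-x)-y=O(|Y|^{-2})$. By \eqref{eq:distance} the image point therefore lies in $\D^2$. Its coordinates are $X+a(x,y)$ and $Y+a(y,-x)$.

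By \eqref{eq:a} the function $a$ is holomorphic near $\cK\times\{-1\}$ and near $\{-1\}\times\C$, and its $1$-jet at a vertex depends only on that of $H$. Replacing $H$ by $h_\kappa$ would make $a$ constant, so $da=0$ at the four vertices. Taylor's formula now shows that $a(x,y)-a(x,-1)$ and $a(y,-x)-a(-1,-x)$ are both $O(|1-x^2||1+y|+|1+y|^2)$ for $x\in\cK$. This is \eqref{eq:side}.
\end{proof}

Next we conjugate the main term of \eqref{eq:side} to a translation. From here on, the constants in $O(\epsilon)$ and the required smallness of $\epsilon$ depend only on the model. In particular they do not depend on $d$.

\begin{lemma}\label{lem:fatou}
If $\epsilon$ is small, there are real holomorphic functions $\Phi,\Theta_\lambda,E,b,c$ on $S_\rho$ such that $\Phi(S_\rho)\subset\cD$,
\begin{equation}\label{eq:abel}
\Phi(t+1)=\Phi(t)+\alpha(\Phi(t)),\qquad \Theta_\lambda(t+1)=\Theta_\lambda(t)+(\beta+\lambda\gamma)(\Phi(t)),
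\end{equation}
and, with $b_\lambda=b+\lambda c$,
\begin{equation}\label{eq:ends}
(\Phi(t),\Theta_\lambda(t))=
\begin{cases}
(t,-2t)+O(1/|t|),&\re t\to-\infty,\\
(E(t),\,b_\lambda(t)-2t)+O(1/|t|),&\re t\to+\infty.
\end{cases}
\end{equation}
The derivatives $\Phi'$ and $\Theta_\lambda'$ are bounded, and $\re\Phi'\ge\frac15$. The functions $E,b,c$ differ from the model functions $E_0,b_0,c_0$ by periodic functions of size $O(\epsilon)$.
\end{lemma}

The subscript $0$ will always refer to the model, and never to the value $\lambda=0$.

\begin{proof}
By \eqref{eq:close}, the equation $\Phi_0(t)+\alpha(\Phi_0(t))=\Phi_0(t+1+f(t))$ defines a real holomorphic function $f=O(\epsilon\br{t}^{-2})$ on $S_{3\rho}$. By the Cauchy estimates $f'$ obeys the same bound on $S_{5\rho/2}$. Hence
\begin{equation*}
u\longmapsto\sum_{j<0}f\bigl(t+j+u(t+j)\bigr)
\end{equation*}
is a contraction of the set of real holomorphic functions on $S_{2\rho}$ bounded by $\rho/2$. Its fixed point satisfies $u=O(\epsilon)$ and $u(t+1)=u(t)+f(t+u(t))$. Let $u_+$ be the same sum taken over all $j\in\mathbb{Z}$. Then $u_+$ is periodic and $O(\epsilon)$. Moreover $u=O(1/|t|)$ at the left end of the strip, and $u-u_+=O(1/|t|)$ at the right end. The functions
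\begin{equation*}
\Phi(t)=\Phi_0(t+u(t)),\qquad E(t)=E_0(t+u_+(t))
\end{equation*}
therefore satisfy \eqref{eq:abel} and \eqref{eq:ends}, and $E-E_0$ is periodic and $O(\epsilon)$.

With $B=(\beta+\lambda\gamma)\circ\Phi$ put
\begin{align*}
\Theta_\lambda(t)&=-2t+\sum_{j<0}(B(t+j)+2),\\
b_\lambda(t)&=\sum_{j<0}(B(t+j)+2)+\sum_{j\ge0}(B(t+j)-1),
\end{align*}
so that $c(t)=\sum_{j\in\mathbb{Z}}\gamma(\Phi(t+j))$. Since $B+2$ and $B-1$ are $O(\br{t}^{-2})$ at the left and right end respectively, the rest of \eqref{eq:abel} and \eqref{eq:ends} follows. If $B$ is replaced by $\beta_0\circ\Phi_0$, these two expressions telescope to $\Theta_0$ and $b_0$. On $S_{2\rho}$ both $\beta\circ\Phi-\beta_0\circ\Phi_0$ and $\gamma\circ\Phi-\gamma\circ\Phi_0$ are $O(\epsilon\br{t}^{-2})$, by \eqref{eq:close} and the Cauchy estimates. Thus $b-b_0$ and $c-c_0$ are periodic and $O(\epsilon)$, and $\Theta_\lambda-\Theta_0$ is bounded on $S_{2\rho}$. Since also $\Phi-\Phi_0=O(\epsilon)$ there, the Cauchy estimates give the claims about derivatives on $S_\rho$.
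\end{proof}

In particular $E(t+1)=E(t)+2$ and $b_\lambda(t+1)=b_\lambda(t)+3$. We now show that a quarter turn around the square is described by the map
\begin{equation*}
R(X,Y)=\bigl(Y+b_\lambda(X),\,-E(X)\bigr).
\end{equation*}

\begin{lemma}\label{lem:passage}
Fix $F=F_\lambda$ and $M$, and let $n$ be a large integer. Suppose that $X\in S_{\rho/2}$, $|X|\le\sqrt n$ and $|Y+2X|\le M$. Then for $-n\le j\le2n$ the points $(X_j,Y_j)=F^{n+j}(X-n,Y-2n)$ lie in $\D^2$, and uniformly
\begin{equation}\label{eq:shadow}
X_j=\Phi(X+j)+O\Bigl(\frac{\log n}n\Bigr),\qquad \re Y_j\le-n.
\end{equation}
Moreover
\begin{equation}\label{eq:return}
\sigma^{-1}F^{3n}\bigl((X,Y)-(n,2n)\bigr)=R(X,Y)-(2n,4n)+O\Bigl(\frac{\log n}n\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:fatou} the map $(t,Z)\mapsto(\Phi(t),\Theta_\lambda(t)+Z)$ is bi-Lipschitz on $S_\rho\times\C$, and its image contains a uniform neighborhood of the image of $S_{3\rho/4}\times\C$. In these coordinates the main term of \eqref{eq:side} is $(t,Z)\mapsto(t+1,Z)$. Let $(t_j,Z_j)$ correspond to $(X_j,Y_j)$, and put
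\begin{equation*}
d_j=|t_j-(X+j)|+|Z_j-(Y+2X-4n)|.
\end{equation*}
By \eqref{eq:ends} we have $d_{-n}=O(1/n)$.

Suppose that $d_j\le\rho/4$ for some $j$ in the given range. By \eqref{eq:ends}, $\Theta_\lambda(t)=\max(-2\re t,\re t)+O(1)$. Hence $\im Y_j$ is bounded and $\re Y_j\le-2n+O(\sqrt n)\le-n$. Also $\br{X_j}\asymp\br{X+j}=O(n)$. So \eqref{eq:side} applies, and gives
\begin{equation*}
d_{j+1}\le d_j+\frac C{n\br{X+j}}.
\end{equation*}
These increments sum to $O(\log n/n)$. By induction $d_j=O(\log n/n)$ throughout, which proves \eqref{eq:shadow}. For $j=2n$ we find from \eqref{eq:ends} that
\begin{equation*}
(X_{2n},Y_{2n})=\bigl(E(X)+4n,\;Y+b_\lambda(X)-2n\bigr)+O(\log n/n).
\end{equation*}
Applying $\sigma^{-1}(X,Y)=(Y,-X)$ gives \eqref{eq:return}.
\end{proof}

The parameter $\lambda$ is used to find an invariant curve for $R$. Let $\cA_s$ be the space of bounded real periodic holomorphic functions on $S_s$, with the supremum norm $\|\cdot\|_s$, and write $[v]=\int_0^1v$. The golden mean satisfies $|e^{2\pi ik\theta}-1|\ge C^{-1}|k|^{-1}$ for $k\neq0$. Using Fourier series we see that for $v\in\cA_s$ with $[v]=0$ and $0<\delta<s\le1$ there is a function $u\in\cA_{s-\delta}$ with
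\begin{equation}\label{eq:cohomological}
u(t+\theta)-u(t)=v(t),\qquad\|u\|_{s-\delta}\le C\delta^{-2}\|v\|_s.
\end{equation}

\begin{lemma}\label{lem:curve}
If $\epsilon$ is small, there are $\lambda\in\R$ and a function $K$ with $K-\mathrm{Id}\in\cA_{\rho/4}$ such that
\begin{equation}\label{eq:curve}
K(t+\theta)+E(K(t-\theta))=b_\lambda(K(t)).
\end{equation}
Both $K-\mathrm{Id}$ and $K'-1$ are $O(\epsilon)$ on $S_{\rho/4}$.
\end{lemma}

\begin{proof}
Let $\rho/4\le s\le\rho/2$, and consider a pair $(K,\lambda)$ for which $|\lambda|$, $\|K-\mathrm{Id}\|_s$ and $\|K'-1\|_s$ are less than a small constant $\epsilon_0$. Let $e\in\cA_s$ be the left side of \eqref{eq:curve} minus the right side. Define operators on $\cA_s$ by
\begin{align*}
\cL v(t)&=K'(t+\theta)v(t)-E'(K(t-\theta))K'(t-\theta)v(t-\theta),\\
\cL_0v(t)&=v(t)-E_0'(t-\theta)v(t-\theta).
\end{align*}
By \eqref{eq:product} the Neumann series for $\cL_0^{-1}$ converges, with a bound independent of $s$. Its terms preserve positivity on $\R$, so $[\cL_0^{-1}c_0]\ge[c_0]>0$. We have $\|\cL-\cL_0\|=O(\epsilon+\epsilon_0)$. Thus, if $\epsilon_0$ and $\epsilon$ are small, $\cL^{-1}$ exists and is uniformly bounded, and $[\cL^{-1}(c\circ K)]\ge[c_0]/2$. Put
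\begin{equation*}
\mu=\frac{[\cL^{-1}e]}{[\cL^{-1}(c\circ K)]},\qquad v=\cL^{-1}(\mu\,c\circ K-e).
\end{equation*}
Then $[v]=0$. Let $u$ solve \eqref{eq:cohomological}, and replace $(K,\lambda)$ by $(K+K'u,\lambda+\mu)$. On $S_{s-2\delta}$ this changes $\lambda$, $K$ and $K'$ by at most $C\delta^{-3}\|e\|_s$.

To first order, the change in $e$ is
\begin{multline*}
K'(t+\theta)u(t+\theta)+E'(K(t-\theta))K'(t-\theta)u(t-\theta)\\
-b_\lambda'(K(t))K'(t)u(t)-\mu\,c(K(t)).
\end{multline*}
Differentiating the definition of $e$, we see that this equals $\cL v+e'u-\mu\,c\circ K=-e+e'u$. So the new error is $\tilde e=e'u+O((\|u\|_{s-\delta}+|\mu|)^2)$, and
\begin{equation*}
\|\tilde e\|_{s-2\delta}\le C\delta^{-4}\|e\|_s^2,
\end{equation*}
provided the new pair still satisfies the bound $\epsilon_0$.

Start with $K=\mathrm{Id}$, $\lambda=0$ and $s_0=\rho/2$. This pair solves \eqref{eq:curve} for the model, by the definition of $b_0$, so the initial error is $O(\epsilon)$. Iterate with $\delta_i=2^{-i-4}\rho$ and $s_{i+1}=s_i-2\delta_i$, so that $s_i$ decreases to $\rho/4$. The norms $e_i$ of the errors satisfy $e_{i+1}\le C16^ie_i^2$, and for small $\epsilon$ induction gives $e_i\le32^{-i}e_0$. The corrections sum to at most $C\sum8^ie_i=O(\epsilon)$. Hence the bound $\epsilon_0$ persists, and the iteration converges on $S_{\rho/4}$ to a solution.
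\end{proof}

By \eqref{eq:mean}, the number $\nu=\exp[\log E'\circ K]$ equals $\frac78+O(\epsilon)$. We now fix $\epsilon$ so small that the lemmas above apply, that $\nu<1$, and that $|K-\mathrm{Id}|<\rho/4$ and $|K'-1|<\frac12$ on $S_{\rho/4}$. We then take any sufficiently large odd $d$, and let $F=F_\lambda$ with $\lambda$ as in Lemma \ref{lem:curve}.

The function $\xi=\psi\circ\Phi\circ K$ is Lipschitz on $S_{\rho/4}$, maps $\R$ onto $(-1,1)$, and tends to $\pm1$ as $\re t\to\pm\infty$. By \eqref{eq:abel},
\begin{equation}\label{eq:xi}
F(\xi(t),-1)=(\xi(t+1),-1).
\end{equation}
For a large integer $n_0$ we write $n_k=2^kn_0$ and $M_k=4n_k-3n_0$. The intervals $[M_k-n_k,M_k+2n_k]$ are adjacent and cover $[0,\infty)$.

\begin{lemma}\label{lem:stable}
If $n_0$ is large, there are a domain $U$ and a bounded holomorphic function $\tau:U\to S_{\rho/4}$ with $\tau(U)\supset[0,1]$, such that $F^m(U)\subset\D^2$ for all $m\ge0$ and $F(U)\cap U\ne\emptyset$. In the coordinates $(x,y)$ we have
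\begin{equation}\label{eq:orbit}
\sigma^{-k}F^{M_k+j}(p)=\bigl(\xi(\tau(p)+k\theta+j),\,-1\bigr)+o(1)\qquad(k\to\infty),
\end{equation}
uniformly for $p\in U$ and $-n_k\le j\le2n_k$.
\end{lemma}

\begin{proof}
The periodic function $E'(K(t))K'(t)/K'(t+\theta)$ is positive on $\R$, and its logarithm has mean $\log\nu$. By \eqref{eq:cohomological} it can be written as $\nu\,\omega(t+\theta)/\omega(t)$, where $\omega$ is real, periodic, holomorphic and zero-free on a thin strip. On this strip we introduce coordinates $(t,r)$ by
\begin{equation*}
(X,Y)=\Gamma(t,r)=\bigl(K(t),\,-E(K(t-\theta))+\omega(t)r\bigr).
\end{equation*}
We have $\Gamma(t+1,r)=\Gamma(t,r)+(1,-2)$, and $R$ commutes with translation by $(1,-2)$. The estimates below are therefore uniform in $\re t$, and $Y+2X$ is bounded for $|r|\le1$.

By \eqref{eq:curve}, the equation $\Gamma(\tilde t,\tilde r)=R(\Gamma(t,r))$ reads
\begin{equation*}
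K(\tilde t)=K(t+\theta)+\omega(t)r,\qquad\omega(\tilde t)\tilde r=E(K(\tilde t-\theta))-E(K(t)).
\end{equation*}
Hence $\tilde t=t+\theta+\omega(t)r/K'(t+\theta)+O(r^2)$ and $\tilde r=\nu r+O(r^2)$. Choose $\nu_1\in(\nu,1)$ and a small $\delta\in(0,\rho/4)$ such that these formulas hold, with $|\tilde r|\le\nu_1|r|$, for $t\in S_{2\delta}$ and $|r|<\delta$.

For $p=\Gamma(t_0,r_0)-(n_0,2n_0)$ define $(t_k,r_k)$ by
\begin{equation*}
\sigma^{-k}F^{M_k-n_k}(p)=\Gamma(t_k,r_k)-(n_k,2n_k),
\end{equation*}
and put $\kappa_k=\log n_k/n_k$. As long as
\begin{equation}\label{eq:region}
t_k\in S_\delta,\qquad|r_k|<\delta,\qquad|K(t_k)|\le\sqrt{n_k},
\end{equation}
Equation \eqref{eq:return} shows that $(t_{k+1},r_{k+1})$ is defined, and that
\begin{equation*}
|t_{k+1}-t_k-\theta|\le C(|r_k|+\kappa_k),\qquad|r_{k+1}|\le\nu_1|r_k|+C\kappa_k.
\end{equation*}
Since $\sum\kappa_k=O(\kappa_0)$, summing over these steps gives
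\begin{equation}\label{eq:sum}
\sum_k\bigl(|t_{k+1}-t_k-\theta|+|r_{k+1}|\bigr)\le C_1(|r_0|+\kappa_0),
\end{equation}
with $C_1\ge1$ independent of $n_0$. Let $U$ be the set of points $p$ with $|\re t_0|<2$, $|\im t_0|<\delta/2$ and $|r_0|<\delta/(4C_1)$. Take $n_0$ so large that $C_1\kappa_0<\delta/4$ and $k+5\le\sqrt{n_k}$ for all $k$. The right side of \eqref{eq:sum} is then less than $\delta/2$, and \eqref{eq:region} follows for all $k$ by induction. By Lemma \ref{lem:passage} all forward images of $U$ lie in $\D^2$.

The same estimates show that $t_k-k\theta$ converges uniformly on $U$ to a holomorphic function $\tau$ with $|\tau-t_0|\le\delta/2$. This function is real when $t_0$ is real and $r_0=0$, so $\tau(U)\supset[0,1]$. Since $K(t_k)+j=K(t_k+j)$, Equation \eqref{eq:orbit} follows from \eqref{eq:shadow}.

Finally let $p=\Gamma(0,0)-(n_0,2n_0)\in U$. By \eqref{eq:close} and \eqref{eq:side},
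\begin{equation*}
F(p)=p+(1,-2)+O(n_0^{-2})=\Gamma(1,0)-(n_0,2n_0)+O(n_0^{-2}),
\end{equation*}
and this point lies in $U$ when $n_0$ is large.
\end{proof}

By Montel's theorem $U$ lies in a Fatou component $\Omega$, and $\Omega$ is invariant because $F(U)$ meets $U$. The maps $\sigma^iF^m$ form a normal family on $\Omega$, so any sequence of them that converges on $U$ converges locally uniformly on $\Omega$.

\begin{lemma}\label{lem:vertices}
The component $\Omega$ is bounded and non-recurrent, and has properties (1) and (3) of Theorem \ref{main}.
\end{lemma}

\begin{proof}
Let $(m_k)$ be any sequence of integers with $M_k+k^2\le m_k\le M_{k+1}-k^2$. We apply \eqref{eq:orbit} with index $k$ or $k+1$, according to the interval containing $m_k$. Since $\xi$ tends to $\pm1$ at the ends of the strip and $\sigma(-1,-1)=v_0$, we find that $\sigma^{-k}F^{m_k}\to v_0$ on $U$, and hence on $\Omega$. Restricting to $k\equiv i \pmod 4$ proves (1).

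In particular no orbit in $\Omega$ converges to the line at infinity. Since $F$ is polynomial and extends to $\PP^2$, the points whose orbits do not converge to this line form a compact subset of $\C^2$. So $\Omega$ is bounded.

By \eqref{eq:orbit} every limit map sends $U$, and hence $\Omega$, into one of the lines $L_i$. If an orbit accumulated at a point $q\in\Omega$, then $q$ and its whole orbit would lie in one line $L_i$. This is impossible, since the orbit of $q$ accumulates at all four vertices. So $\Omega$ is non-recurrent.

Now fix $p\in\Omega$. As the sequence $(m_k)$ was arbitrary, $F^m(p)$ is within $o(1)$ of $v_k$ for all but $O(k^2)$ of the $4n_k$ times $m\in[M_k,M_{k+1})$. Since $M_{k+1}\sim8n_k$, the measures in (3) with $n=M_{k+1}$ and $k\equiv i\pmod4$ converge to
\begin{equation*}
\tfrac1{15}\bigl(8\delta_{v_i}+4\delta_{v_{i-1}}+2\delta_{v_{i-2}}+\delta_{v_{i-3}}\bigr).
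\end{equation*}
This limit depends on $i$, which proves (3).
\end{proof}

\begin{lemma}
The component $\Omega$ has property (2) of Theorem \ref{main}.
\end{lemma}

\begin{proof}
Since $4\theta$ is irrational, there are a sequence of indices $k\to\infty$ with $k\equiv i\pmod4$, and integers $l_k=O(k)$, such that $k\theta-l_k\to0$. By \eqref{eq:orbit}, for each $j\in\mathbb{Z}$ the maps $F^{M_k-l_k+j}$ converge along this sequence to a limit map $h_j$ with
\begin{equation*}
h_j(p)=\sigma^i\bigl(\xi(\tau(p)+j),-1\bigr)\qquad(p\in U).
\end{equation*}
We have $h_{j+1}=h_j\circ F=F\circ h_j$ and $F(\Omega)=\Omega$. Therefore all the $h_j$ have the same image $\Sigma_i$, and $F(\Sigma_i)=\Sigma_i$. Since $\tau(U)\supset[0,1]$, this image contains $I_i$. By the open mapping theorem it is a domain in $L_i$, and it is bounded by Lemma \ref{lem:vertices}.

By Montel's theorem $\Sigma_i$ lies in the Fatou set of the one-variable polynomial $F|_{L_i}$. So it does not contain the parabolic fixed points $v_{i-1}$ and $v_i$. As the lines $L_i$ meet only at the vertices, the sets $\Sigma_i$ are pairwise disjoint. By \eqref{eq:xi} the iterates converge to $v_i$ on $I_i$, and by Vitali's theorem they do so on all of $\Sigma_i$.
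\end{proof}

Theorem \ref{main} is now proved.

\begin{remark}
The degree $d$ comes from Mergelyan's theorem, and we have not estimated it. The construction relies on invariant lines, so it does not decide whether limit sets are unique for H\'enon maps.
\end{remark}

\section{Arbitrary limit sets}

In this section $F$ is any holomorphic endomorphism of $\PP^2$ of degree at least $2$, and $\Omega$ is a non-recurrent invariant Fatou component. Let $h=\lim F^{n_j}$ be a non-constant limit map, and give $\Sigma=h(\Omega)$ the Riemann surface structure of Theorem \ref{thm:smooth}. Since $F\circ h=h\circ F$ and $h:\Omega\to\Sigma$ is open and onto, $F$ restricts to a holomorphic self-map of $\Sigma$. We will use that every iterate of $F$ has only finitely many fixed points.

\begin{proposition}\label{prop:attracting}
The map $F:\Sigma\to\Sigma$ has no attracting fixed point.
\end{proposition}

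Suppose that $q=h(p_0)$ is such a point. We will follow the orbits of $\Omega$ until they leave a neighborhood of $q$. This produces a second limit set, which we will show meets $\Omega$.

The derivative $DF(q)$ has an eigenvalue $\lambda_1$ along $\Sigma$ with $|\lambda_1|<1$. Since $q\in\partial\Omega$ is not in the Fatou set, the other eigenvalue satisfies $|\lambda_2|\ge1$. Choose coordinates $(z,w)$ centered at $q$ in which $DF(q)$ is diagonal and a neighborhood of $q$ in the surface $\Sigma$ is given by $\{w=0\}$. We use the maximum norm. Put $\kappa=(1+|\lambda_1|)/2$. Let $B$ be a bidisk about $q$, of radius $r$ so small that $q$ is the only fixed point in $B$ and that $F-DF(q)$ is $(1-\kappa)$-Lipschitz on $B$. Since $\{w=0\}$ is invariant, there is $C\ge1$ such that
\begin{equation}\label{eq:local}
|z\circ F|\le\kappa\max(|z|,|w|),\qquad|w\circ F|\le C|w|\qquad\text{on }B.
\end{equation}

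\begin{lemma}\label{lem:cone}
Let $(z_i,w_i)$ and $(z_i',w_i')$, $0\le i\le m$, be two orbit segments in $B$ with $w_m=w_m'$. Then $|z_m-z_m'|\le\kappa^m|z_0-z_0'|$.
\end{lemma}

\begin{proof}
Write $a_i=|z_i-z_i'|$ and $b_i=|w_i-w_i'|$. If $a_i\le b_i$, then $a_{i+1}\le\kappa b_i\le b_{i+1}$. So if $a_i\le b_i$ for some $i$, then $a_m\le b_m=0$. Otherwise $b_i<a_i$ for all $i$, and then $a_{i+1}\le\kappa a_i$ for all $i<m$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:attracting}}]
In a chart, take a ball $V\Subset\Omega$ centered at $p_0$ with $h(\overline V)\subset B\cap\{w=0\}$. Intersecting $V$ with a complex line through $p_0$, we obtain a disk $\Delta$ on which $z\circ h$ is not constant. Choose a concentric disk $\Delta'\Subset\Delta$ and $0<\delta<r/C$ with
\begin{equation}\label{eq:circle}
|z\circ h|>\delta\quad\text{on }\partial\Delta'.
\end{equation}
Let $B_\delta=B\cap\{|w|\le\delta\}$. By \eqref{eq:local} we have $F(B_\delta)\subset B$. For large $j$, let $m_j$ be the supremum of all $m$ such that $F^{n_j+i}(\overline V)\subset B_\delta$ for $0\le i\le m$. Again by \eqref{eq:local},
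\begin{equation}\label{eq:contract}
|z\circ F^{n_j+i}|\le\max(\kappa^ir,\delta)\quad\text{on }\overline V,\qquad0\le i\le m_j.
\end{equation}
If some $m_j$ were infinite, this would give $|z\circ h|\le\delta$ on $V$, contrary to \eqref{eq:circle}. So each $m_j$ is finite. Also $m_j\to\infty$, because $F^i(h(\overline V))\subset B\cap\{w=0\}$ for every $i$.

After passing to a subsequence, $F^{n_j+m_j-i}$ converges to a limit map $g_i$ for each $i\ge0$. We have $F\circ g_{i+1}=g_i$, and by \eqref{eq:contract}
\begin{equation}\label{eq:backward}
g_i(\overline V)\subset\{|z|\le\delta,\ |w|\le\delta\}\qquad(i\ge0).
\end{equation}
By the maximality of $m_j$ and \eqref{eq:local}, the maximum of $|w\circ g_0|$ on $\overline V$ is at least $\delta/C$. The value of a constant limit map is a fixed point, and $q$ is the only one in $B$. Hence $g_0$ is not constant. By \eqref{eq:backward} every point of $g_0(V)$ is the end of arbitrarily long orbit segments in $B$, so by Lemma \ref{lem:cone} the function $w$ is injective on $g_0(V)$. Thus $w\circ g_0$ is not constant on $V$. After tilting the line through $p_0$ slightly, we may assume that $w\circ g_0$ is not constant on $\Delta$, while \eqref{eq:circle} still holds.

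Along a further subsequence, the functions $z\circ g_{m_j}$ converge locally uniformly on $\Delta$ to a function $u$ with $|u|\le\delta$. Let $Z\subset\Delta'\times\Delta$ be the set of solutions $(\zeta,\zeta')$ of
\begin{equation}\label{eq:system}
z(h(\zeta))=u(\zeta'),\qquad w(g_0(\zeta))=w(g_0(\zeta')).
\end{equation}
Since $z(h(p_0))=0$, Rouch\'e's theorem and \eqref{eq:circle} give a point $\zeta_0\in\Delta'$ with $z(h(\zeta_0))=u(\zeta_0)$. So $(\zeta_0,\zeta_0)\in Z$.

We claim that $Z$ is discrete. By \eqref{eq:circle} the projection $(\zeta,\zeta')\mapsto\zeta'$ from $Z$ to $\Delta$ is proper, and it has finite fibers. If $Z$ had positive dimension, this projection would be onto. Then every value of $w\circ g_0$ on $\Delta$ would be attained on $\Delta'$, which contradicts the maximum principle.

An isolated solution of two holomorphic equations in two variables persists under small perturbations. The system
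\begin{equation*}
z(F^{n_j}(\zeta))=z(g_{m_j}(\zeta')),\qquad w(F^{n_j+m_j}(\zeta))=w(g_0(\zeta'))
\end{equation*}
converges locally uniformly to \eqref{eq:system}, so it has a solution $(\zeta,\zeta')$ for large $j$. The orbit segments of length $m_j$ starting at $F^{n_j}(\zeta)$ and at $g_{m_j}(\zeta')$ both lie in $B$. They have the same initial $z$-coordinate and the same final $w$-coordinate. By Lemma \ref{lem:cone},
\begin{equation*}
g_0(\zeta')=F^{n_j+m_j}(\zeta)\in\Omega.
\end{equation*}
The orbit of $\zeta'$ therefore accumulates at a point of $\Omega$, contrary to non-recurrence.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:classification}}]
By Theorem \ref{thm:smooth}, a limit set $\Sigma$ that is not a fixed point is an injectively immersed hyperbolic Riemann surface. We apply Theorem \ref{thm:surface} to $F:\Sigma\to\Sigma$. This map does not have finite order, since the iterates of $F$ have finitely many fixed points. By Proposition \ref{prop:attracting} it has no attracting fixed point. What remains are Cases (2) and (3).

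Fixed points, disks and annuli were already known to occur (see \cite{BFP}). The punctured disk occurs by Theorem \ref{thm:BFP}, and Case \eqref{case:escape} occurs by Theorem \ref{main}. In Case \eqref{case:escape} the limit set cannot be unique, by Theorem \ref{thm:LP}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABT} M. Astorg and L. Boc Thaler, \emph{Dynamics of skew-products tangent to the identity}, arXiv:2204.02644.

\bibitem{ABDPR} M. Astorg, X. Buff, R. Dujardin, H. Peters and J. Raissy, \emph{A two-dimensional polynomial mapping with a wandering Fatou component}, Ann. of Math. 184 (2016), 263--313.

\bibitem{BS} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. II. Stable manifolds and recurrence}, J. Amer. Math. Soc. 4 (1991), 657--679.

\bibitem{BBS} V. Beltrami, A. M. Benini and A. Saracco, \emph{Escaping Fatou components with disjoint hyperbolic limit sets}, Math. Z. 307 (2024), article 37.

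\bibitem{BSZ} A. M. Benini, A. Saracco and M. Zedda, \emph{Invariant escaping Fatou components with two rank-one limit functions for automorphisms of $\C^2$}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem{BB} P. Berger and S. Biebler, \emph{Emergence of wandering stable components}, J. Amer. Math. Soc. 36 (2023).

\bibitem{BT} L. Boc Thaler, \emph{Spiral domains and Lavaurs-type renormalization for parabolic germs of $\C^2$}, arXiv:2606.23247.

\bibitem{BFP} L. Boc-Thaler, J. E. Forn{\ae}ss and H. Peters, \emph{Fatou components with punctured limit sets}, Ergodic Theory Dynam. Systems 35 (2015); arXiv:1308.3407.

\bibitem{CCL} R. Calleja, A. Celletti and R. de la Llave, \emph{A KAM theory for conformally symplectic systems: efficient algorithms and their validation}, J. Differential Equations 255 (2013).

\bibitem{FS} J. E. Forn{\ae}ss and N. Sibony, \emph{Classification of recurrent domains for some holomorphic maps}, Math. Ann. 301 (1995), 813--820.

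\bibitem{JL} D. Jupiter and K. Lilov, \emph{Invariant nonrecurrent Fatou components of automorphisms of $\C^2$}, arXiv:math/0309253.

\bibitem{LM} M. Levi and J. Moser, \emph{A Lagrangian proof of the invariant curve theorem for twist mappings}, Proc. Sympos. Pure Math. 69, Amer. Math. Soc., 2001.

\bibitem{LP} M. Lyubich and H. Peters, \emph{Classification of invariant Fatou components for dissipative H\'enon maps}, Geom. Funct. Anal. 24 (2014), 887--915.

\bibitem{Mi} J. Milnor, \emph{Dynamics in one complex variable}, third edition, Princeton University Press, 2006.

\bibitem{Su} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics I}, Ann. of Math. 122 (1985), 401--418.

\bibitem{Ta} F. Takens, \emph{Heteroclinic attractors: time averages and moduli of topological conjugacy}, Bol. Soc. Brasil. Mat. 25 (1994), 107--120.

\bibitem{Ue} T. Ueda, \emph{Holomorphic maps on projective spaces and continuations of Fatou maps}, Michigan Math. J. 56 (2008), 145--153.

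\bibitem{We} B. J. Weickert, \emph{Nonwandering, nonrecurrent Fatou components in $\PP^2$}, Pacific J. Math. 211 (2003), 391--397.

\end{thebibliography}

\end{document}
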